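\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem \ref{three}}
\newtheorem*{thmB}{Theorem \ref{alldim}}
\newtheorem*{thmC}{Theorem \ref{special}}
\newtheorem*{thmD}{Theorem \ref{lower}}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spin}{Spin}
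\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nr}{N}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cvol}{covol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sharp index bounds]{Sharp index bounds for virtual properties\\ of arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For arithmetic Kleinian groups defined by rational quadratic forms, DeBlois, Miller and Patel bounded the index of a subgroup that embeds geodesically in $\SO^+(6,1;\Z)$. We determine the worst-case growth of this index in terms of the covolume $V$. It is $V^{(\log 2+o(1))/\log\log V}$ in each commensurability class and $V^{1/2+o(1)}$ over all classes. We also find the optimal exponent in every higher dimension. We then show that every arithmetic hyperbolic manifold of simplest type, of any dimension and over any field, has a special cover of degree at most $(2+V)^A$ with $A$ an absolute constant. This cover contains an embedded totally geodesic hypersurface, and we show that polynomial degree is necessary for that property.
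\end{abstract}
\maketitle

By Agol's theorem \cite{Agol}, the fundamental group of a closed hyperbolic $3$--manifold has a special subgroup of finite index. Here, as in \cite{Chu,DMP}, a group is \emph{special} if it embeds in a finitely generated right-angled Coxeter group. This includes all subgroups of finitely generated right-angled Artin groups \cite{DJ}. Bergeron--Haglund--Wise \cite{BHW} had earlier found special subgroups of finite index in arithmetic lattices of simplest type, in all dimensions. Neither theorem estimates the index. This paper studies its growth in the arithmetic setting.

Let $k\subset\R$ be a totally real number field with ring of integers $\cO$. Let $q$ be a quadratic form over $k$ of signature $(n,1)$, $n\geq3$, all of whose other conjugates are positive definite. A lattice $\Gamma<\SO^+(q,\R)=\mathrm{Isom}^+(\Hy^n)$ is \emph{of simplest type over $k$} if it is commensurable with $\SO^+(q,\cO)$. We always write $V$ for its covolume.

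A \emph{geodesic embedding} of $\Delta<\mathrm{Isom}^+(\Hy^n)$ in $\SO^+(N,1;\Z)$ is an injective homomorphism for which there is an equivariant linear isometric embedding $\R^{n,1}\to\R^{N,1}$. For cocompact lattices $\Delta$, Mostow rigidity makes this the same as an injective homomorphism whose image stabilizes an $(n+1)$--dimensional time-like subspace. Let $\iota_N(\Gamma)$ be the least index of a subgroup of $\Gamma$ with such an embedding. The case $N=6$ is the one exploited by Agol--Long--Reid \cite{ALR}. The reflection group $\Gamma_{P_6}$ of a right-angled polyhedron $P_6$ has index $2^73^45$ in $\Or^+(6,1;\Z)$, so $\Hy^3/\Gamma$ has a special cover of degree at most $2^73^45\,\iota_6(\Gamma)$ that immerses totally geodesically in $\Hy^6/\Gamma_{P_6}$.

For $k=\Q$ and $n=3$, DeBlois--Miller--Patel \cite[Thm 2.1]{DMP} proved that $\iota_6(\Gamma)\leq C_\epsilon D\,V^\epsilon$, with both constants depending on the commensurability class. For $q=\langle z_1,z_2,z_3,-z_4\rangle$ their bound on $D$ has order $(z_1z_2z_3z_4)^{2.975\cdot10^{13}}$. Chu \cite{Chu} obtained the uniform bound $120$ for the Bianchi groups themselves, and treated one cocompact family. It is left open in \cite{DMP} whether the dependence on the class or on the volume can be removed. Our first theorem shows that for $\iota_6$ neither can, and identifies the size of each. Put
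\[ a(q)=\prod_{q\text{ anisotropic over }\Q_p}(p+1). \]

\newcommand\ThreeThm{Let $\Gamma$ be commensurable with $\SO^+(q,\Z)$, where $q$ is a rational form of signature $(3,1)$. Then as $V\to\infty$, uniformly in $q$,
\[ \iota_6(\Gamma)\leq a(q)\,V^{(\log2+o(1))/\log\log V}\qquad\text{and}\qquad \iota_6(\Gamma)\leq V^{1/2+o(1)}. \]
Both bounds are sharp, even for torsion-free lattices. The constant $\log 2$ cannot be lowered in any commensurability class, and the exponent $1/2$ is attained by a sequence of cocompact lattices.}
\begin{thmA}\ThreeThm\end{thmA}

The proof also gives $\iota_6(\Gamma)\leq C_\epsilon\,a(q)V^\epsilon$ for all $V$, with $C_\epsilon$ depending on $\epsilon$ alone. For the integral diagonal form above $a(q)\leq3z_1z_2z_3z_4$, and $a(q)=1$ whenever $\Gamma$ is not cocompact. In higher dimensions the optimal exponent is as follows.

\newcommand\AllDimThm{Let $n\geq3$ and $N\geq n+3$, and put
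\[ t=\Big\lfloor\frac{n+1}{4}\Big\rfloor,\qquad \theta_n=\frac{t+1}{2(n+1-2t)}\leq\frac12. \]
For every $\epsilon>0$, all lattices $\Gamma<\mathrm{Isom}^+(\Hy^n)$ of simplest type over $\Q$ satisfy $\iota_N(\Gamma)\leq C(n,\epsilon)V^{\theta_n+\epsilon}$. Conversely, there are torsion-free such lattices with $V\to\infty$ and $\iota_N(\Gamma)\geq c(N)V^{\theta_n}$, where $c(N)>0$.}
\begin{thmB}\AllDimThm\end{thmB}

Finite-volume right-angled polyhedra do not exist in high dimensions, so special subgroups must be found differently in general. We make the theorem of Bergeron--Haglund--Wise effective, with no restriction on dimension, field or compactness.

\newcommand\SpecialThm{There is an absolute constant $A$ such that every lattice $\Gamma$ of simplest type has a subgroup $\Delta$ of index at most $(2+V)^A$ which embeds in a finitely generated right-angled Artin group, and for which $\Hy^n/\Delta$ contains a properly embedded totally geodesic hypersurface. The index is also at most $C(n,k,\epsilon)V^{\theta_n+\epsilon}$ for every $\epsilon>0$.}
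\begin{thmC}\SpecialThm\end{thmC}

Corollary \ref{rf} applies this to geodesic residual finiteness growth. Our last theorem shows that the dependence on volume is not a feature of $P_6$. For a hyperbolic $3$--manifold $M$ of volume $V$, let $\eta(M)$ be the least degree of a cover that contains a properly embedded totally geodesic surface.

\newcommand\LowerThm{\textup{(1)} Each commensurability class in Theorem \ref{three} contains manifolds with $V\to\infty$ and $\eta(M)\geq V^{(\log2-o(1))/\log\log V}$.

\textup{(2)} For some $c>0$ there are closed arithmetic hyperbolic $3$--manifolds of simplest type with $V\to\infty$ and $\eta(M)\geq V^c$.

The same lower bounds hold for the degree of any cover of $M$ that immerses totally geodesically in the reflection orbifold of a right-angled hyperbolic polyhedron, of any dimension.}
\begin{thmD}\LowerThm\end{thmD}

Thus Theorem \ref{special} is optimal up to the value of $A$, which we have not evaluated. All our lower bounds concern geodesic embeddings or totally geodesic surfaces. They do not decide whether the groups of Theorem \ref{three} have abstractly special subgroups of bounded index.

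Several ingredients are borrowed. Adding a complementary ternary form is the strategy of \cite{ALR,Chu,DMP}. Counting primes against volume is done in \cite{DMP} with Borel's formula \cite{Borel}, and our version follows the pattern of Borel--Prasad \cite{BP}. Controlling intersections of hyperplanes by congruences goes back to Millson \cite{Millson} and is central to \cite{BHW}, and the map to an Artin group is that of Haglund--Wise \cite{HW}. What makes it quantitative here is a transference theorem from the geometry of numbers. Class field towers were used to count lattices in \cite{BL}. The device of letting many split primes in a tower outweigh its discriminant comes from OpenAI's disproof of the unit distance conjecture, as presented in \cite{Alon}.

\section{Arithmetic Preliminaries}

This section fixes notation and records a covolume formula. Our references are \cite{OM} for quadratic forms and \cite{MR} for quaternion algebras.

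\subsection{Notation}
Put $s=n+1\geq4$. The form $q(x)=(x,x)$ lives on an $s$--dimensional $k$--vector space $X$. From now on $d$, $D$ and $h$ are the degree, discriminant and class number of $k$. A prime is \textbf{odd} if it does not divide $2$. The letter $C$ denotes an absolute constant that may change from line to line.

We use three standard facts. First, every ideal class contains an integral ideal of norm at most $\sqrt D$, so $h\leq\zeta_k(2)D\leq2^dD$. This holds for any number field, with $D$ the absolute discriminant. Second, by the unit theorem, if $\Sigma$ is a finite set of odd primes then
\begin{equation}\label{selmer}
\#\{\alpha\in k^*/k^{*2}: v_\fp(\alpha)\text{ is even for all odd }\fp\notin\Sigma\}\leq2^{2d+|\Sigma|}h.
\end{equation}
Third, a lattice of simplest type over $k$ satisfies
\begin{equation}\label{degree}
d\leq C(n)\log(2+V).
\end{equation}
See \cite[Lem 4.3]{CF} for $n=3$ and \cite[\S\S3.3, 4.1]{Bel} for $n\geq4$.

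\subsection{$\cO$--Lattices and Their Residue Spaces}
Given a fractional ideal $\fc$ and an $\cO$--lattice $L\subset X$, put $L^\#=\{x\in X:(x,L)\subset\fc\}$. We call $L$ \textbf{integral} if $L\subset L^\#$, and \textbf{square-free} if in addition $\fp L_\fp^\#\subset L_\fp$ for all $\fp$. A square-free lattice has \textbf{residue spaces}
\[ F_\fp=L_\fp^\#/L_\fp,\qquad F'_\fp=L_\fp/\fp L_\fp^\#, \]
of dimensions $j_\fp$ and $s-j_\fp$ over $\cO/\fp$. In local arguments we scale $q$ so that $\fc_\fp=\cO_\fp$, and write $\pi$ for a uniformizer. If $\fp$ is odd then $L_\fp$ has an orthogonal basis on which $q$ takes $s-j_\fp$ unit values and $j_\fp$ values of valuation one. The reductions of $\pi q$ and $q$ make $F_\fp$ and $F_\fp'$ non-degenerate quadratic spaces, and $\Or(L_\fp)\to\Or(F_\fp)\times\Or(F'_\fp)$ is onto.

\begin{lemma}\label{finite}
Let $F$ be a non-degenerate quadratic space of dimension $j$ over a field of odd order $Q$, and let $U$ be a totally isotropic subspace of dimension $b$. Let $P(U)<\Or(F)$ be the subgroup that preserves $U$ and acts trivially on $U^\perp/U$. Then
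\[ Q^{\binom j2}\leq|\Or(F)|\leq3Q^{\binom j2},\qquad Q^{\binom{j-b}2}\leq[\Or(F):P(U)]\leq6\,Q^{\binom{j-b}2}. \]
\end{lemma}

\begin{proof}
The first estimate is read off from the order formulas for finite orthogonal groups. The group $P(U)$ is an extension of $\GL(U)$ by a group of order $Q^{b(j-2b)+\binom b2}$, and $\frac12Q^{b^2}\leq|\GL(U)|\leq Q^{b^2}$. Finally, $\binom j2-b(j-2b)-\binom b2-b^2=\binom{j-b}2$.
\end{proof}

\subsection{A Covolume Formula}
Let $\Lambda_L$ be the kernel of the spinor norm on $\SO(L)$, and let $K_\fp$ be the preimage of $\SO(L_\fp)$ in $\Spin(q,k_\fp)$. Then $\Lambda_L$ is the image of $\Spin(q,k)\cap\prod K_\fp$, and the latter group is dense in $\prod K_\fp$ by strong approximation. Put $\omega_m=\prod_{i=1}^{m-1}\vol(\mathbb S^i)$. The next lemma is a form of Siegel's mass formula.

\begin{lemma}\label{mass}
If $L$ is square-free then
\[ \cvol(\Lambda_L)=D^{s(s-1)/4}\,\omega_n^{-1}(2\omega_s)^{1-d}\prod_\fp\nu_\fp^{-1}, \]
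where $\nu_\fp>0$ depends only on $L_\fp$. Writing $Q=\Nr\fp$ and $j=j_\fp$, we have:
\begin{enumerate}
\item $1-3Q^{-2}\leq\nu_\fp\leq1$ if $\fp$ is odd and $j=0$;
\item $\frac14\leq\nu_\fp\,Q^{j(s-j)/2}\leq9$ for every odd $\fp$; and
\item $\prod_{\fp\mid2}\nu_\fp\leq8^{ds^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Equip $\fg=\mathfrak{so}(q)$ with the form $\beta(Y,Y')=-\frac12\mathrm{tr}(YY')$. At each place normalize measure on $\fg$ so that the box spanned by a basis has volume $|\det\beta|^{1/2}$, computed in that basis. Let $\nu$ denote the resulting Haar measures on the spin and orthogonal groups, and put $\nu_\fp=\nu(K_\fp)$. By the product formula, the product of these measures is $D^{\dim\fg/2}$ times Tamagawa measure. The Tamagawa number of $\Spin(q)$ is $1$ \cite{Weil}. At the real places $\nu(\SO(m))=\omega_m$, and $\beta$ induces the metric of curvature $-1$ on $\Hy^n$, up to sign. Strong approximation now gives the formula.

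Let $\fp$ be odd, and let $\mathcal J$ consist of the endomorphisms that map $L_\fp^\#$ into $L_\fp$ and $L_\fp$ into $\fp L_\fp^\#$. The Cayley transform $Y\mapsto(1+Y/2)(1-Y/2)^{-1}$ is a measure-preserving bijection from $\fg\cap\mathcal J$ to the kernel of $\Or(L_\fp)\to\Or(F_\fp)\times\Or(F'_\fp)$. For an orthogonal basis $(e_a)$ of $L_\fp$, the maps $Y_{ab}(x)=(x,e_b)e_a-(x,e_a)e_b$ with $a<b$ form an orthogonal basis of $\fg$, and $\beta(Y_{ab},Y_{ab})=q(e_a)q(e_b)$. A basis of $\fg\cap\mathcal J$ is obtained on multiplying $Y_{ab}$ by $\pi$ when $q(e_a)$ and $q(e_b)$ are both units. Hence
\[ \nu(\Or(L_\fp))=Q^{-j(s-j)/2}\cdot Q^{-\binom j2}|\Or(F_\fp)|\cdot Q^{-\binom{s-j}2}|\Or(F'_\fp)|. \]
The group $K_\fp$ double covers a subgroup of index at most $4$ in $\SO(L_\fp)$, so Lemma \ref{finite} gives (2). If $j=0$ then the spinor norms of $\SO(L_\fp)$ are exactly the unit classes \cite[92:5]{OM}, and the index is $2$. So $\nu_\fp=Q^{-\binom s2}|\SO(F'_\fp)|$, which gives (1).

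For $\fp\mid2$ put $\mathcal M=\End(L_\fp)\cap\End(L_\fp^\#)$. The Cayley transform identifies $\Or(L_\fp)\cap(1+4\mathcal M)$ with $\fg\cap4\mathcal M$, which has volume at most $1$ because $\beta$ is integral on it. Thus $\nu_\fp\leq2|\mathcal M/4\mathcal M|$, which gives (3).
\end{proof}

\section{Index bounds for geodesic embeddings}

In this section we prove the following two theorems, apart from the sharpness of $\log2$, which is established in Section \ref{obstruct}.

\begin{thm}\label{three}\ThreeThm\end{thm}
\begin{thm}\label{alldim}\AllDimThm\end{thm}

The index is governed by the action of $\Gamma$ on a discriminant group $L^\#/L$. In \ref{choose} we compare the cost of trivializing this action with the covolume, over an arbitrary field $k$. We deduce the upper bounds in \ref{upper} and give the extremal examples in \ref{examples}.

\subsection{}\label{choose}
Let $\Gamma$ be of simplest type over $k$. It normalizes a finite-index subgroup of $\SO^+(q,\cO)$, whose $k$--span is $\End(X)$ by Borel density. By the Skolem--Noether theorem each $\gamma\in\Gamma$ therefore has the form $g/\sqrt\mu$, where $g\in\GL(X)$ multiplies $q$ by $\mu\in k^*$. The \textbf{multiplier} $\gamma\mapsto\mu$ is a homomorphism to $k^*/k^{*2}$ with kernel $\Gamma_1=\Gamma\cap\SO(q,k)$.

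The group $\Gamma_1$ preserves an $\cO$--lattice. Start with $\fc=\cO$, and let $L$ be maximal among integral $\Gamma_1$--invariant lattices. For each $\fp$ the lattice $L+(\fp^{-1}L\cap\fp L^\#)$ is again integral and invariant, so it equals $L$. Hence $L$ is square-free. Replacing $(L_\fp,\fc_\fp)$ by $(L_\fp^\#,\fp^{-1}\fc_\fp)$ at one prime gives another square-free invariant lattice, with the two residue spaces at $\fp$ interchanged. After finitely many such moves we may assume that
\begin{itemize}
\item $j_\fp\leq s/2$ for all $\fp$; and
\item if $\fp$ is odd and $j_\fp=s/2$, the Witt index of $F_\fp$ is at least that of $F'_\fp$.
\end{itemize}

Let $J$ be the set of odd primes with $j_\fp>0$, and let $S$ be the set of odd primes at which some multiplier has odd valuation. Put
\[ r=|S|+|J|,\qquad W=\prod_{\fp\in J}\Nr\fp^{\,j_\fp(s-j_\fp)/2}\prod_{\fp\in S,\ j_\fp\leq1}\Nr\fp. \]
Since $j(s-j)/2\geq j$ for $j\leq s/2$,
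\begin{equation}\label{Wlow}
W\geq\prod_{\fp\in S}\Nr\fp\prod_{\fp\in J}\Nr\fp.
\end{equation}
At most $dx$ primes have norm at most $x$. So for all $B\geq1$ and $\epsilon>0$,
\begin{equation}\label{absorb}
B^r\leq C(B,\epsilon)^d\,W^\epsilon.
\end{equation}

\begin{prop}\label{volume}
We have $V\geq(s/C)^{ds^2/4}\,D^{s^2/16}\,C^{-r}\,W$.
\end{prop}

\begin{proof}
Spinor norms on $\SO(L)$ have even valuation at odd primes outside $J$. Applying \eqref{selmer} to multipliers and then to spinor norms gives
\[ [\Gamma:\Gamma_1\cap\Lambda_L]\leq2^{4d+r}h^2\leq2^{6d+r}D^2. \]

Let $\fp\in S$ have $j=j_\fp\leq1$. We claim that $\Gamma_1$ preserves a non-zero totally isotropic subspace of $F'_\fp$. Choose $g/\sqrt\mu\in\Gamma$, with $g$ scaled so that $v_\fp(\mu)=1$. As $\Gamma_1$ is normal in $\Gamma$, it preserves $M=gL_\fp^\#$. The dual of $M$ is $\mu^{-1}gL_\fp$, so $M$ is square-free with $\dim M^\#/M=s-j>j$. Consequently $M^\#\not\subset L_\fp^\#$, for otherwise $L_\fp\subset M\subset M^\#\subset L^\#_\fp$.

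Take the least $e\geq1$ such that $Y=\fp^eM^\#$ lies in $L_\fp^\#$. Then $(Y,Y)\subset\fp^{2e-1}\cO_\fp$. The image of $Y$ in $F_\fp$ is totally isotropic, hence zero because $j\leq1$. Thus $Y\subset L_\fp$. Its image in $F'_\fp$ is totally isotropic, and it is non-zero by minimality of $e$. This proves the claim.

By Hensel's lemma the action of $K_\fp$ on $F_\fp'$ includes that of $\Spin(F'_\fp)$. Since $\dim F'_\fp\geq3$, the stabilizer of our subspace in this finite group is a proper parabolic subgroup, of index greater than $\Nr\fp$. Strong approximation therefore gives
\[ [\Lambda_L:\Gamma_1\cap\Lambda_L]\geq\prod_{\fp\in S,\ j_\fp\leq1}\Nr\fp. \]
Combine the two displayed bounds with Lemma \ref{mass}. Stirling's formula gives $\omega_n,\,2\omega_s\leq(C/s)^{s^2/4}$, and $s(s-1)/4-2\geq s^2/16$ for $s\geq4$. The proposition follows.
\end{proof}

\begin{prop}\label{index}
There are an integral lattice $L'\supset L$ and a subgroup $\Gamma_2<\Gamma_1$ that preserves $L'$ and acts trivially on $L'^\#/L'$, with
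\[ [\Gamma:\Gamma_2]\leq2^{2d+ds^2}h\,6^r\,W^{\theta_n}. \]
If $k=\Q$ and $n=3$ then also $[\Gamma:\Gamma_2]\leq2^{18+r}a(q)$.
\end{prop}

\begin{proof}
For $\fp\in J$ choose a maximal totally isotropic subspace $U_\fp\subset F_\fp$, and define $L'$ by $L'/L=\bigoplus U_\fp$. Let $\Gamma_2$ consist of the elements of $\Gamma_1$ that act through $P(U_\fp)$ on $F_\fp$ for $\fp\in J$, and trivially on $F_\fp$ for $\fp\mid2$. It acts trivially on $L'^\#/L'$, and by \eqref{selmer}
\[ [\Gamma:\Gamma_2]\leq2^{2d+|S|}h\cdot2^{ds^2}\prod_{\fp\in J}[\Or(F_\fp):P(U_\fp)]. \]
Write $j=j_\fp$ and $u=\lfloor j/2\rfloor\leq t$. An anisotropic space over a finite field has dimension at most two, so $j-\dim U_\fp\leq u+1$. Moreover
\[ \binom{u+1}2=\frac{u+1}{2(s-2u)}\cdot u(s-2u)\leq\theta_n\cdot\frac{j(s-j)}2. \]
Lemma \ref{finite} now gives the first bound.

If $k=\Q$ and $s=4$ then $j\leq2$. The index of $P(U_p)$ is $2$ unless $F_p$ is an anisotropic plane, when it is $2(p+1)$. In that case $F'_p$ is also anisotropic by our choice of $L$, so $q$ is anisotropic over $\Q_p$. This gives the second bound.
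\end{proof}

\subsection{}\label{upper}
For the rest of the section $k=\Q$. Scaling $q$ by a positive rational number, we take $\fc=\Z$. The following gluing argument makes it unnecessary to estimate the denominators of a change of basis.

\begin{lemma}\label{glue}
If $\Delta<\SO^+(q,\Q)$ preserves an integral lattice $L'$ and acts trivially on $L'^\#/L'$, then $\Delta$ embeds geodesically in $\SO^+(n+3,1;\Z)$.
\end{lemma}

\begin{proof}
In codimension three there is no $p$--adic obstruction to representing one form by another. So by the Hasse--Minkowski theorem we may regard $X$ as a subspace of $\Q^{n+3,1}$ \cite[63:21, 66:3]{OM}. A ternary form over $\Q_2$ represents all square classes with at most one exception, so $X^\perp$ contains a vector whose norm is an odd integer. Choose an integral lattice $L''$ in $X^\perp$ containing that vector, and put
\[ G=L'\oplus L'',\qquad I=G+(\Z^{n+3,1}\cap G^\#). \]
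Then $I^\#=G^\#\cap(\Z^{n+3,1}+G)=I$. So $I$ is odd, indefinite and unimodular, and hence isometric to $\Z^{n+3,1}$.

Extend $\gamma\in\Delta$ by the identity on $X^\perp$. The orthogonal projection $y$ to $X$ of any $x\in I$ lies in $L'^\#$. Therefore $\gamma x-x=\gamma y-y\in L'\subset I$, and $\gamma$ preserves $I$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems \ref{three} and \ref{alldim}]
By Lemma \ref{glue}, $\iota_N(\Gamma)\leq[\Gamma:\Gamma_2]$ for $N\geq n+3$. For $0<\delta<1$, Propositions \ref{volume} and \ref{index} and \eqref{absorb} give
\[ W^{1-\delta}\leq C(n,\delta)V,\qquad[\Gamma:\Gamma_2]\leq C(n,\delta)W^{\theta_n+\delta}. \]
Choosing $\delta$ with $(\theta_n+\delta)/(1-\delta)=\theta_n+\epsilon$ proves the upper bound in Theorem \ref{alldim}. As $\theta_3=1/2$, it also proves the second bound in Theorem \ref{three}.

Now let $n=3$. By \eqref{Wlow}, $W\geq|S|!\,|J|!\geq2^{-r}r!$, so Proposition \ref{volume} gives $r!\leq C^{r+1}V$. Hence $r\leq(1+o(1))\log V/\log\log V$, and $2^r\leq C_\epsilon V^\epsilon$, both uniformly in $q$. The second bound of Proposition \ref{index} completes the proof.
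\end{proof}

\subsection{}\label{examples}
For a prime $p\equiv5\pmod8$ let
\[ q_p=\langle-2,1,\dots,1\rangle\oplus p\,\langle2,1,\dots,1\rangle, \]
where the summands have ranks $s-2t$ and $2t$. Let $L=\Z^s$ and let $\Gamma^{(p)}$ be the level $3$ congruence subgroup of $\Lambda_L$. It is torsion-free, of index at most $3^{s^2}$. The isometry class of $L_2$ is independent of $p$, so Lemma \ref{mass} shows that $\cvol(\Gamma^{(p)})$ is comparable to $p^{t(s-2t)}$, with constants depending only on $n$.

Modulo $p$, $-1$ is a square and $2$ is not. So neither residue space at $p$ is a sum of hyperbolic planes, and both have dimension at least $2t$. For $n=3$ the form is anisotropic over $\Q_p$, and $\Gamma^{(p)}$ is cocompact. Since $\theta_n\,t(s-2t)=\binom{t+1}2$, the next proposition proves the lower bound in Theorem \ref{alldim} and the sharpness of $1/2$ in Theorem \ref{three}.

\begin{prop}
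We have $\iota_N(\Gamma^{(p)})\geq c(N)\,p^{\binom{t+1}2}$.
\end{prop}

\begin{proof}
Let $\phi$ be a geodesic embedding of a finite-index subgroup $\Delta$, with equivariant isometric embedding $f$. The representation of $\Delta$ on $X\otimes\R$ is absolutely irreducible and unbounded, while $\phi(\Delta)$ is bounded on the orthogonal complement of the image of $f$. So $f$ spans the space of equivariant linear maps $X\otimes\R\to\R^{N,1}$. That space is defined over $\Q$. Thus a multiple of $f$ identifies $(X,\lambda q_p)$ with a subspace of $\Q^{N,1}$, for some rational $\lambda>0$. Write $*$ for duals with respect to $\lambda q_p$.

Let $I=\Z^{N,1}$ and $M=X\cap I$. The group $\Delta$ acts on the definite lattice $X^\perp\cap I$ through a finite group, which has order at most $3^{N^2}$. Let $\Delta'$ be the kernel of this action. As $I$ is unimodular and $M$ is primitive, each $y\in M^*$ is the projection of some $x\in I$. For $\gamma\in\Delta'$ we get $\gamma y-y=\phi(\gamma)x-x\in M$. So $\Delta'$ acts trivially on $M^*/M$.

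Depending on the parity of $v_p(\lambda)$, a multiple $G$ of $L_p$ or of $L_p^\#$ satisfies $pG^*\subset G\subset G^*$. Then $F=G^*/G$ is one of the two residue spaces of $L$, up to scaling. Put $G'=G+(M_p\cap G^*)$. Its dual is $G+(M_p^*\cap G^*)$, so $G'\subset G'^*$ and $\Delta'$ acts trivially on $G'^*/G'$. In other words, $U=G'/G$ is totally isotropic and $\Delta'$ acts on $F$ through $P(U)$.

Since $\dim U<\frac12\dim F$ and $\dim F\geq2t$, we have $\dim F-\dim U\geq t+1$. By strong approximation the image of $\Lambda_L$ in $\Or(F)$ is that of $K_p$, which has index at most $8$. Lemma \ref{finite} gives $[\Lambda_L:\Delta']\geq\frac18p^{\binom{t+1}2}$. Finally, $[\Lambda_L:\Delta']\leq3^{s^2+N^2}[\Gamma^{(p)}:\Delta]$.
\end{proof}

\section{Special subgroups of explicit level}

We return to an arbitrary field $k$. Theorem \ref{special} will follow from the estimates of \ref{choose} and the next result, in which the level does not depend on $q$.

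\begin{thm}\label{level}
Let $L$ be integral with respect to some $\fc$, and let $m\geq10^5s^4D^{2/d}$ be an integer. Then
\[ \Delta(L,m)=\{\gamma\in\SO^+(q,k):(\gamma-1)L^\#\subset mL\} \]
embeds in a finitely generated right-angled Artin group, and $\Hy^n/\Delta(L,m)$ contains a properly embedded totally geodesic hypersurface.
\end{thm}

For example, every principal congruence subgroup of $\SO^+(n,1;\Z)$ of level at least $10^5(n+1)^4$ is special. We construct a family of hyperplanes in \ref{walls} and use it to prove the theorems in \ref{artin}.

\subsection{}\label{walls}
Let $\sigma_1=\mathrm{id},\dots,\sigma_d$ be the embeddings of $k$. Put $\kappa=(\Nr\fc)^{-1/d}$ and $(x,y)_i=\kappa\,\sigma_i((x,y))$. These forms extend to the summands of $X\otimes_\Q\R=X_1\oplus\dots\oplus X_d$. Write $\langle\ ,\ \rangle$ for their sum, and realize $\Hy^n$ in $X_1$ as a sheet of $(x,x)_1=-1$. Each $x\in\Hy^n$ determines a Euclidean norm by $\|w\|_x^2=\langle w,w\rangle+2\langle w,x\rangle^2$, and $\sum_i|(w,w')_i|\leq\|w\|_x\|w'\|_x$. For any fractional ideal $\mathfrak a$, the inequality of arithmetic and geometric means gives
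\begin{equation}\label{amgm}
\sum_i\kappa\,|\sigma_i(\alpha)|\geq d\,(\Nr\mathfrak a)^{1/d}\qquad\text{for }0\neq\alpha\in\mathfrak a\fc.
\end{equation}
Set
\[ \rho=s\sqrt d\,D^{1/d},\qquad T=9\rho^2. \]

Call $x\in\Hy^n$ \textbf{thick} if $\|z\|_x\geq1$ for every non-zero isotropic $z\in L$. If $q$ is anisotropic then all points are thick. Otherwise $k=\Q$, and we scale $q$ so that $\fc=\Z$. Two isotropic vectors of $L$ with $\|\cdot\|_x<1$ are then orthogonal, hence proportional. So the points that are not thick form a disjoint union of open horoballs. In particular thick points exist.

We use Banaszczyk's transference theorem \cite[Thm 2.2]{Ban} in the following form: the covering radius of a Euclidean lattice, times the length of a shortest non-zero vector of its dual, is at most its rank.

\begin{lemma}\label{cover}
If $x$ is thick then $L^\#$ has covering radius at most $\rho$ for $\|\cdot\|_x$.
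\end{lemma}

\begin{proof}
The dual of $L^\#$ for $\langle\ ,\ \rangle$ is $\kappa^{-1}\mathfrak d^{-1}\fc^{-1}L$, where $\mathfrak d$ is the different of $k$. The Euclidean dual is its image under reflection in the vector $x$, which preserves $\|\cdot\|_x$. For $y\in\mathfrak d^{-1}\fc^{-1}L$ we have $q(y)\in(\mathfrak d\fc)^{-2}\fc$. If $q(y)\neq0$, then \eqref{amgm} gives $\|\kappa^{-1}y\|_x\geq\sqrt d\,D^{-1/d}$. For non-zero isotropic $y$ the same bound holds by thickness. The rank is $ds$, and the lemma follows.
\end{proof}

A \textbf{wall} is a hyperplane $H_v=\{y\in\Hy^n:(v,y)_1=0\}$ with
\[ v\in L^\#,\qquad(v,v)_1>0,\qquad\langle v,v\rangle\leq T. \]
If $H_v$ passes within distance $R$ of $x$ then
\begin{equation}\label{near}
\|v\|_x^2\leq T\cosh2R,
\end{equation}
so the walls form a locally finite family. Among the vectors $v$ as above that define a given wall, exactly one pair $\pm v$ minimizes $(v,v)_1$. We call these its \textbf{normals}. The set of normals is invariant under $\Delta(L,m)$. Define $\tau>2$ by $\cosh\tau=4$ if $q$ is anisotropic and $\cosh\tau=200T$ otherwise.

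\begin{lemma}\label{separate}
Walls exist, and any two walls $H,H'$ at distance greater than $\tau$ are separated by a wall disjoint from both.
\end{lemma}

\begin{proof}
Suppose first that the common perpendicular of $H$ and $H'$ contains a thick point $x$ at distance at least $1$ from both. Let $e$ be its unit tangent at $x$, pointing toward $H'$. By Lemma \ref{cover} there is $u\in L^\#$ with $\|u-2\rho e\|_x\leq\rho$. For $y\in H'$ put $y_0=-\langle y,x\rangle$. Then $\langle y,e\rangle\geq y_0\tanh1$ and $\|y\|_x<\sqrt2\,y_0$, so
\[ \langle u,y\rangle\geq\rho\,y_0\,(2\tanh1-\sqrt2)>0. \]
Likewise $\langle u,y\rangle<0$ for $y\in H$. Hence $(u,u)_1>0$. As $\langle u,u\rangle\leq\|u\|_x^2\leq T$, the hyperplane $H_u$ is the required wall. This argument did not use that $H$ and $H'$ are walls, so it also shows that walls exist.

In the remaining case $q$ is isotropic. After a unit segment is removed from each end, the common perpendicular lies in one horoball $\{x:\|z\|_x<1\}$, with $z\in L$ primitive and isotropic. Choose an isotropic $z'\in X$ with $(z,z')=-1$, and let $E=\{z,z'\}^\perp\subset X_1$. With the sign of $z$ chosen suitably, upper half-space coordinates on $\Hy^n$ are given by
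\[ (\xi,\lambda)\mapsto\lambda^{-1}\big(z'+\xi+\tfrac12(|\xi|^2+\lambda^2)z\big),\qquad\xi\in E,\ \lambda>0. \]
Write $v\in L^\#$ as $bz'+\bar v+cz$ with $\bar v\in E$, so that $b=-(v,z)\in\Z$. If $b\neq0$ then $H_v$ is a hemisphere of radius $\sqrt{q(v)}/|b|$. If $b=0$ it is the vertical plane $\bar v\cdot\xi=c$, and $|\bar v|^2=q(v)$. The horoball is $\{\lambda>\sqrt2\}$, so $H$ and $H'$ both reach height greater than $\sqrt2\exp(-1)>1/2$. Each is thus vertical or a hemisphere of radius in $(1/2,\sqrt T\,]$. They are not both vertical, since their distance is positive.

Suppose $H=H_v$ is vertical and $H'$ has radius $R'$. Their Euclidean distance is $R'(\cosh\dist(H,H')-1)>1$. Replace $v$ by an integer multiple with $1\leq q(v)\leq T$. The walls $H_{v\pm z}$ are parallel to $H$, one on each side, at Euclidean distance at most $1$. One of them separates $H$ from $H'$.

Suppose finally that $H$ and $H'$ have radii $R,R'$, and that their centers differ by $\delta e$ with $\delta\geq0$ and $|e|=1$. Then
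\[ |\delta^2-R^2-R'^2|=2RR'\cosh\dist(H,H')>100T, \]
so $\delta>10\sqrt T$. The projection $\bar L$ of $L\cap z^\perp$ to $E$ is a positive definite integral lattice. By transference its dual has covering radius at most $n-1<\rho$. Since $L\cap z^\perp$ is a direct summand of $L$, every vector of this dual is $\bar u$ for some $u\in L^\#\cap z^\perp$. Choose such a $u$ with $|\bar u-2\rho e|\leq\rho$. The values of $\bar u\cdot\xi$ on $H$ and on $H'$ lie in intervals separated by a gap of at least
\[ \rho\delta-3\rho(R+R')>4\rho\sqrt T>1. \]
So for some integer $i$ the vertical wall $H_{u+iz}$ separates $H$ from $H'$.
\end{proof}

Call a pair of normals \textbf{close} if their walls are at distance at most $\tau$. This includes equal and crossing walls. Write $\equiv$ for congruence modulo $mL$.

\begin{lemma}\label{congruence}
If $u,v$ and $u',v'$ are close pairs with $u\equiv u'$ and $v\equiv v'$, then $(u,v)=(u',v')$.
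\end{lemma}

\begin{proof}
A close pair has $|(u,v)_i|\leq\cosh\tau\sqrt{(u,u)_i(v,v)_i}$ for all $i$, so $\sum_i|(u,v)_i|\leq T\cosh\tau$. The difference $(u,v)-(u',v')$ lies in $m\fc$. If it were non-zero, \eqref{amgm} would give $dm\leq2T\cosh\tau$. The right side is $72ds^2D^{2/d}$ in the anisotropic case and $32400s^4$ in the isotropic case, contrary to the choice of $m$.
\end{proof}

\subsection{}\label{artin}
We now label the walls by the congruence classes of their normals.

\begin{proof}[Proof of Theorem \ref{level}]
Write $\Delta=\Delta(L,m)$. By Lemma \ref{congruence}, close normals $v\equiv v'$ satisfy
\begin{equation}\label{same}
(v,v)=(v,v')=(v',v').
\end{equation}
In particular $v\not\equiv-v$, and walls with congruent normals do not cross. Since $\gamma v\equiv v$ for $\gamma\in\Delta$, the $\Delta$--translates of a wall are pairwise disjoint or equal. This gives the embedded hypersurface, once we know that $\Delta$ is torsion-free.

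Define a right-angled Artin group $G$ as follows. Take a letter $g_v$ for each congruence class of normals, with $g_{-v}=g_v^{-1}$. There are finitely many. Declare $g_u$ and $g_v$ adjacent, so that they commute, if there are normals $u'\equiv u$ and $v'\equiv v$ whose walls cross.

Let $x,x'$ lie on no wall. Along a generic path from $x$ to $x'$, record the letter $g_v$ at each crossing of a wall $H_v$ into the side $(v,\cdot)_1>0$. A generic homotopy of the path inserts or deletes cancelling pairs, or pushes the path across a codimension-two intersection of walls. The walls through such an intersection cross pairwise, so the last move only reorders commuting letters. We thus obtain a well-defined $w(x,x')\in G$, and $w(\gamma x,\gamma x')=w(x,x')$ for $\gamma\in\Delta$. Hence $\phi_x(\gamma)=w(x,\gamma x)$ defines a homomorphism $\Delta\to G$. Changing $x$ conjugates it.

We claim that a non-empty word read along a generic geodesic segment is non-trivial in $G$. If not, the solution of the word problem in $G$ \cite{HM} provides a subword $g_v\,w\,g_v^{-1}$ in which every letter of $w$ is adjacent to $g_v$. The segment enters the positive side of $H_v$ at a point $y$, and later leaves the positive side of a different wall $H_{v'}$ at a point $y'$, where $v'\equiv v$. Thus
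\[ (v-v',y)_1<0<(v-v',y')_1. \]
If $v$ and $v'$ were close then $v-v'$ would be isotropic by \eqref{same}, and its pairing with $\Hy^n$ could not change sign. So they are not close.

By Lemma \ref{separate}, some wall separates $H_v$ from $H_{v'}$ and is disjoint from both. Among the finitely many such walls choose $H_u$ so that none of the others separates it from $H_v$. By Lemma \ref{separate} again, $u$ and $v$ are close. The letter $g_u^{\pm1}$ occurs in $w$, so there are normals $u''\equiv u$ and $v''\equiv v$ whose walls cross. By Lemma \ref{congruence} the pairs $u,v$ and $u'',v''$ have the same Gram matrix. Then $H_u$ crosses $H_v$, a contradiction. The claim follows.

Therefore an element of $\ker\phi_x$ preserves every component of the complement of the walls. It then preserves each side of each wall, so it fixes every normal. The normals span $X_1$, because $\Delta$ acts irreducibly. Hence $\phi_x$ is injective, and in particular $\Delta$ is torsion-free.
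\end{proof}

\begin{thm}\label{special}\SpecialThm\end{thm}

\begin{proof}
Take $L'$ and $\Gamma_2$ from Proposition \ref{index}. Let $m=\lceil10^5s^4D^{2/d}\rceil$ and $\Delta=\Gamma_2\cap\Delta(L',m)$. This group has the required properties by Theorem \ref{level}. The coset of $\gamma\in\Gamma_2$ modulo $\Delta$ is determined by the $\cO$--linear map $L'^\#\to L'/mL'$ induced by $\gamma-1$. There are $m^{ds^2}$ such maps, so
\begin{equation}\label{total}
[\Gamma:\Delta]\leq(Cs^4)^{ds^2}D^{2s^2+1}\,6^r\,W^{\theta_n}.
\end{equation}
For fixed $n$ and $k$ this is at most $C(n,k,\epsilon)V^{\theta_n+\epsilon}$, as in \ref{upper}.

For the uniform bound put $Z=s^{ds^2}D^{s^2}W$. Since $3^r\leq W$, the right side of \eqref{total} is at most $Z^C$. By Proposition \ref{volume} and \eqref{absorb} there is an absolute constant $C_0$ with
\[ V\geq(s/C_0)^{ds^2/4}D^{s^2/16}W^{1/2}. \]
If $s\geq C_0^2$ this gives $Z\leq V^{16}$. For the finitely many smaller $s$ it gives $Z\leq C^dV^{16}$, and \eqref{degree} applies. In all cases $Z\leq(2+V)^C$.
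\end{proof}

The same construction extends the bounds on geodesic residual finiteness growth in \cite[\S4]{DMP} to all closed manifolds of simplest type.

\begin{cor}\label{rf}
There is an absolute constant $A'$ with the following property. If $\Gamma$ is a cocompact lattice of simplest type and $\alpha\in\Gamma-\{1\}$ has translation length $\ell(\alpha)$, then some subgroup of index at most $(2+V)^{A'}(1+\ell(\alpha))$ does not contain $\alpha$.
\end{cor}

\begin{proof}
Keep the notation of the last proof. We may assume $\alpha\in\Delta$. As $q$ is anisotropic, \eqref{amgm} shows that non-zero vectors of $L'$ have $\|\cdot\|_x\geq\sqrt d$ for all $x$. By \eqref{near}, a wall meeting the unit ball about $x$ has normals with $\|v\|_x\leq6\rho$. By packing, each coset of $L'$ contains at most $(1+12\rho/\sqrt d)^{ds}$ such vectors. Also $[L'^\#:L']\leq2^{ds}W$. So a unit ball meets at most $Z^C$ walls.

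For $x$ near the axis of $\alpha$, the word length of $\phi_x(\alpha)$ is therefore at most $Z^C(1+\ell(\alpha))$. By \cite[Thm 1.1]{BHP}, a non-trivial element of word length $l$ in a right-angled Artin group lies outside a subgroup of index at most $l+1$. Take the preimage of that subgroup in $\Delta$.
\end{proof}

\section{Obstructions from totally geodesic surfaces}\label{obstruct}

Our remaining lower bounds come from Atkin--Lehner involutions that reduce the volume of a $3$--manifold without reducing the area of any totally geodesic surface in it. We prove a general estimate in \ref{area} and specialize it in \ref{towers}.

\subsection{}\label{area}
Let $K$ be a quadratic extension of the totally real field $k$ with exactly one complex place. Let $\cA=\cB_0\otimes_kK$, where $\cB_0$ is a quaternion algebra over $k$, and suppose that $\cA$ is ramified at all real places of $K$. Such algebras define exactly the commensurability classes of simplest type in dimension three \cite[\S10.2]{MR}. Write $P$ for projectivization, $h_K$ for the class number of $K$, and $V_0$ for the covolume of the projectivized norm one group of a maximal order of $\cA$.

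We use Miyamoto's theorem \cite{Miy}: a finite-volume hyperbolic $3$--manifold with totally geodesic boundary has volume at least $c_0$ times the area of its boundary, where $c_0>0$ is absolute.

\begin{prop}\label{AL}
Let $\fP_1,\dots,\fP_r$ be primes of $K$ that are unramified in $\cA$ and lie over distinct primes of $k$, each of which splits in $K$. Put $\Psi=\prod(\Nr\fP_i+1)$. Then the commensurability class of $\cA$ contains a manifold $M$ with
\[ \vol(M)\leq C^dV_0\Psi\qquad\text{and}\qquad\eta(M)\geq\frac{2^r}{C^d\,h_KV_0}. \]
\end{prop}

\begin{proof}
Let $\cE$ be an Eichler order of level $\prod\fP_i$, so that $\cvol(P\cE^1)=V_0\Psi$ \cite[\S11.2.2]{MR}. Let $\mathcal N$ be the normalizer of $\cE$ in $P\cA^*$. The reduced norm embeds $\mathcal N/P\cE^1$ in $K^*/K^{*2}$, and its valuations at the $\fP_i$ define a homomorphism $\psi\colon\mathcal N\to(\Z/2)^r$.

Suppose that a product of distinct $\fP_i$, times the square of an ideal, has a totally positive generator $\alpha$. Then $\alpha$ is a reduced norm from the normalizer of every completion of $\cE$. It is also a reduced norm from $\cA^*$, so by strong approximation it is the norm of an element normalizing $\cE$. Thus the index of $\psi(\mathcal N)$ is at most the narrow class number, which is at most $4^dh_K$. As $\mathcal N/P\cE^1$ is an elementary abelian $2$--group, we can choose $P\cE^1<\Gamma<\mathcal N$ so that $\psi$ maps $\Gamma/P\cE^1$ isomorphically onto $\psi(\mathcal N)$.

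Let $\Gamma'$ be the kernel of the conjugation action of $\Gamma$ on $\cE/3\cE$. It is torsion-free by Minkowski's lemma, and it has index at most $3^{32d}$. So $M=\Hy^3/\Gamma'$ satisfies
\begin{equation}\label{volM}
\vol(M)\leq3^{32d}\,V_0\Psi/|\psi(\mathcal N)|,\qquad|\psi(\mathcal N)|\geq2^r/(4^dh_K).
\end{equation}

We claim that every Fuchsian subgroup $\Phi<\Gamma$ of finite coarea has coarea at least $40^{-d}\Psi$. By \cite[\S9.5]{MR}, $\Phi$ is arithmetic, and its invariant quaternion algebra is a $k$--subalgebra $\cB\subset\cA$ with $\cB\otimes_kK=\cA$. Since $\Phi$ normalizes $\cB$, the Skolem--Noether theorem gives $\Phi<P\cB^*$. So the norm of an element of $\Phi$ has valuations of equal parity at $\fP_i$ and at its conjugate $\overline\fP_i$. At $\overline\fP_i$ the order $\cE$ is a maximal order in a matrix algebra, so that parity is even. Hence $\psi(\Phi)=0$, and $\Phi<P\cE^1$.

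Now $(k^*\cap K^{*2})/k^{*2}$ has order two, so a subgroup of index at most two in $\Phi$ lies in $P(\cE\cap\cB)^1$. If $\fp_i$ is the prime below $\fP_i$ then $\cB_{\fp_i}=\cA_{\fP_i}$. Therefore $\cE\cap\cB$ lies in an Eichler order of $\cB$ of level $\prod\fp_i$. By \cite[Thm 11.1.1, \S11.2.2]{MR}, the projectivized norm one group of that order has coarea
\[ \frac{8\pi D^{3/2}\zeta_k(2)}{(4\pi^2)^d}\,\Psi\prod_{\fp\in\mathrm{Ram}_f(\cB)}(\Nr\fp-1)\geq2\cdot40^{-d}\Psi. \]
This proves the claim.

A properly embedded totally geodesic surface in a finite cover $M'$ of $M$ has finite area. Cutting along it and applying the claim and Miyamoto's theorem gives $\vol(M')\geq c_040^{-d}\Psi$. Comparison with \eqref{volM} bounds the degree of the cover as stated.
\end{proof}

\subsection{}\label{towers}
For part (2) below we need the Golod--Shafarevich criterion with prescribed splitting, in the following form \cite[\S\S5--6]{TV}. Let $k_0$ be a real quadratic field in which $u$ primes ramify, and let $\Sigma$ be a finite set of inert primes with $u\geq4+2\sqrt{|\Sigma|+3}$. Then $k_0$ has totally real unramified extensions of arbitrarily large degree in which $p\cO_{k_0}$ splits completely for each $p\in\Sigma$.

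\begin{thm}\label{lower}\LowerThm\end{thm}

\begin{proof}
In both constructions $\eta(M)\to\infty$, so $V\to\infty$ by Theorem \ref{special}.

(1) Here $k=\Q$, and $K$ and $\cA$ are fixed. Apply Proposition \ref{AL} with one prime over each of the first $r$ rational primes that split in $K$ and do not meet the ramification of $\cA$. These primes have positive density, so $\log V\leq(1+o(1))\,r\log r$. Hence $r\geq(1-o(1))\log V/\log\log V$. Since $\eta(M)$ is at least a fixed positive multiple of $2^r$, this proves (1).

(2) Let $u$ be large, let $a$ be the product of the first $u$ primes, and let $k_0=\Q(\sqrt a)$. Then $\log a=O(u\log u)$. Implied constants in this proof are absolute. Since neither $a$ nor $a(a-1)$ is a square, we can choose a set $\Sigma$ of $\lfloor u^2/5\rfloor$ odd primes $p$ with
\[ \Big(\frac ap\Big)=-1,\qquad\Big(\frac{a-1}p\Big)=1. \]
These are inert in $k_0$. The element $\beta=a+\sqrt a$ is totally positive. Its norm $a(a-1)$ is a non-square modulo each $p\in\Sigma$, so $\beta$ is a non-square in $\cO_{k_0}/p$. The criterion gives totally real fields $k\supset k_0$ of arbitrarily large degree $d$, with $D=(4a)^{d/2}$. Each has $|\Sigma|d/2$ primes over $\Sigma$, and $\beta$ is a non-square modulo all of them.

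By Minkowski's theorem there is a non-zero $\vartheta\in\cO$ with $|\vartheta|\leq\sqrt D$ and $|\sigma_i\vartheta|<1$ for $i>1$. Necessarily $|\vartheta|>1$. So $\alpha=1-\vartheta^2$ is negative at exactly one place, and $|\Nr\alpha|\leq D$. At most $\log_2D$ primes divide $\alpha$. Each remaining prime over $\Sigma$ splits in one of $k(\sqrt\alpha)$ and $k(\sqrt{\alpha\beta})$. Thus one of these fields, call it $K$, splits
\[ r\geq|\Sigma|d/4-\log_2D \]
of them. It has exactly one complex place, and its absolute discriminant satisfies $D_K\leq4^dD^2|\Nr(\alpha\beta)|\leq a^{O(d)}$.

Let $\cB_0$ be ramified at $\sigma_2,\dots,\sigma_d$, at $\sigma_1$ if parity requires it, and nowhere else. Then $\cA=\cB_0\otimes_kK$ is a division algebra ramified exactly at the real places of $K$, so its manifolds are closed. We have $h_K\leq4^dD_K$, and by \cite[Thm 11.1.3]{MR}
\[ V_0=D_K^{3/2}\zeta_K(2)(4\pi^2)^{1-2d}\leq D_K^{3/2}. \]
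Proposition \ref{AL} gives a manifold with
\[ \log\eta(M)\geq d\Big(\frac{u^2\log2}{20}-O(u\log u)\Big). \]
Fix $u$, and with it $\Sigma$, so that the right side is at least $d$. There are at most $|\Sigma|d$ factors in $\Psi$, each of bounded size. So $\log V\leq d/c$ for some $c>0$ independent of $d$. Hence $\eta(M)\geq V^c$, and letting $d\to\infty$ proves (2).

For the last assertion, suppose that a finite cover $M'$ of $M$ immerses totally geodesically in $\Hy^N/\Gamma_P$, with $P$ right-angled. Then $\pi_1M'<\Gamma_P$ preserves a copy of $\Hy^3$. This copy does not lie in one translate of $P$, since $P$ meets each orbit only once. So some mirror of $\Gamma_P$ meets it in a plane. Distinct mirrors that meet belong to different standard generators, and these are not conjugate in a right-angled Coxeter group. The translates of our mirror are therefore pairwise disjoint or equal, and they are locally finite. Hence the plane projects to a properly embedded totally geodesic surface in $M'$, and $M'\to M$ has degree at least $\eta(M)$.
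\end{proof}

Taking $P=P_6$ gives $\eta(M)\leq2^73^45\,\iota_6(\pi_1M)$. Part (1) therefore shows that the constant $\log2$ is sharp in every commensurability class, which completes the proof of Theorem \ref{three}.

\end{document}
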